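# Derivation of the bending–torsion model for a thin viscous thread from the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rod model for the bending and twisting of a viscous thread is the limit of the three-dimensional free boundary problem for an incompressible Newtonian liquid. The thread has thickness $h$ and an arbitrary smooth cross-section. It is moved by a body force and by rigid grips at one or both ends. Displacements and rotations are not assumed small, and inertia may be kept or dropped. For small $h$ the Navier–Stokes or Stokes problem has a unique strong solution on any given compact part of the lifespan of the rod. Its deformation gradient differs from the rotation of the cross-sections of the rod by $O(h^{1/2})$, uniformly in space and time. The lifespan is infinite if one end is free, or if a slack thread hangs between two fixed grips.

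## 1. Introduction

A thread of honey or molten glass sags under its weight, buckles when its ends are pushed together, and coils when it meets a plate. In such motions the liquid bends and twists much as an elastic rod does. They are usually computed from a rod model in which the elastic strains are replaced by their rates.

We consider a slack thread of length $1$ and thickness $h$. As $h\to0$ it is expected to obey four laws:

1) the middle curve is inextensible, and the cross-sections move rigidly and stay normal to it;
2) the contact force balances the body force and the inertia;
3) the contact couple balances the moment of the contact force;
4) the contact couple is linear in the rates of bending and twist, with Trouton's factor $3$ in the bending coefficients.

These laws go back to Trouton [22] and Taylor [20]. The planar model without inertia is the *viscida* of Buckmaster, Nachman and Ting [6]. Spatial models, which also allow stretching, were developed in [9, 17]; see [2] for an overview and [21] for the sagging thread. All these derivations are formal. Moreover, Pitrou [16] points out that, as a correction to the string model, the rod model keeps some terms and discards others. As far as we know, neither convergence to a viscous rod nor existence of the three-dimensional flow over the time needed for a finite deflection has been proved. We prove both, with an error estimate. We neglect surface tension, and we immerse the grips in the liquid so that there are no contact lines.

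The local theory of the free boundary problem [3, 18] does not give a time interval independent of $h$. In our units the viscous time of a cross-section is of order $h^4$, the flow map moves far from the identity, and Korn's constant is of order $1/h$. Unlike in elasticity, there is no stored energy to control the shape. We therefore cover the thread by cells of diameter of order $h$ and estimate the velocity on each cell up to a rigid motion of the *deformed* cell. Large rotations then never enter the constants. The dissipation in the bending regime is so small that, even if it were concentrated in one cell, that cell would be strained by only $O(h^{1/2})$.

We first obtain uniform estimates for the Stokes system in a deformed thread (Lemma 3.2). In Proposition 4.1 we show that a bound on the energy and the dissipation keeps every cell nearly rigid. In Lemmas 5.1 and 5.2 we transplant the motion of the rod to the actual liquid domain, and in Theorem 5.3 a relative energy estimate gives existence and convergence together. Finally, in Proposition 6.1 we solve the limit model.

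For elastic rods the bending–torsion model was derived by Mora and Müller [14] from the rigidity theorem of [11]. We use their localization to cells, and we treat the shrinking end regions as single cells, as Tambača and Velčić [19] do for junctions. Corollary 3.3 is a version of Griso's decomposition [13]. The closest evolutionary results concern viscoelastic solids. Friedrich and Machill [10] treat small deflections, and Neukamm and Richter [15] obtain a bending model as an evolutionary $\Gamma$-limit. Both are quasistatic and rely on an elastic energy.

For liquids, thin layers on a substrate are treated rigorously in [5, 23], and flows in fixed thin channels in [4], where a relative energy is also used. Lagrangian energy estimates for time derivatives, combined with Stokes regularity, are a standard tool for free boundary problems; see e.g. [8].

## 2. Setting up the problem

Let $S\subset\mathbb R^2$ be a bounded domain with smooth boundary. We write its points as $\xi=(0,\xi_2,\xi_3)$ and normalize it by
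$$|S|=1,\qquad \int_S\xi_2=\int_S\xi_3=\int_S\xi_2\xi_3=0.$$
Let $P_0\subset\{x_1\le0\}$ and $P_1\subset\{x_1\ge0\}$ be bounded sets such that $P_0\cup((0,\infty)\times S)$ and $P_1\cup((-\infty,0)\times S)$ are domains with smooth boundary. The reference domain is
$$\Omega^h=hP_0\cup\big((0,1)\times hS\big)\cup(e_1+hP_1).$$
We put $s=\min\{1,\max\{0,x_1\}\}$ and regard functions of $s\in[0,1]$ as functions on $\Omega^h$. In the cylindrical part $x=se_1+h\xi$. A prime denotes $\partial_s$, a dot denotes $\partial_t$, and $\hat\psi$ is the matrix of $\psi\times\cdot$.

The end $i\in\{0,1\}$ is *held* if it encloses a solid grip. This means that a bounded component $\Gamma_i$ of the boundary of the corresponding smooth domain is singled out, and we put $\Gamma_i^h=ie_1+h\Gamma_i$. The end $0$ is held, and the end $1$ is held or *free*. The union of the sets $\Gamma_i^h$ is $\Gamma^h$, and the rest of $\partial\Omega^h$ is the free surface.

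The initial position of the liquid is
$$y^0(x)=\gamma^0(x_1)+R^0(x_1)(0,x_2,x_3)^T,\qquad (\gamma^0)'=R^0e_1,\qquad R^0\in C^\infty(\mathbb R;\mathrm{SO}(3)).$$
We write $J=\det\nabla y^0=1+O(h)$. The grip $i$ performs a smooth rigid motion with position $c_i(t)$ and rotation $Q_i(t)$, where $c_i(0)=\gamma^0(i)$, $Q_i(0)=I$ and $\dot Q_i=\hat\omega_iQ_i$. Its velocity is $g=\dot c_i+\dot Q_i(y^0-\gamma^0(i))$. Using fixed cut-offs in $x_1$, we extend $g$ to $\Omega^h$ with derivatives bounded independently of $h$. The body force is $h^2f$, where $f=f(t,s)$ is smooth.

For a deformation $y$, a velocity $v$ and a pressure $p$ we write
$$F=\nabla y,\quad D\phi=\nabla\phi\,F^{-1},\quad e(\phi)=\operatorname{sym}D\phi,\quad L=Dv,\quad \Sigma=2e(v)-pI.$$
The free boundary problem in Lagrangian form is
$$\begin{aligned}
&\dot y=v,\qquad y(0)=y^0,\\
&h^2J(\rho\dot v-f)=\operatorname{div}(J\Sigma F^{-T}),\qquad \operatorname{tr}Dv=0\quad\text{in }\Omega^h,\\
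&\Sigma F^{-T}\nu=0\ \text{ on }\partial\Omega^h\setminus\Gamma^h,\qquad v=g\ \text{ on }\Gamma^h.
\end{aligned}\tag{2.1}$$
Here $\rho=0$ gives the Stokes equations. For $\rho=1$ we get the Navier–Stokes equations at the Reynolds number $h^2$, at which inertia competes with bending, and we also prescribe $v(0)=v^0$. A *strong solution* on $[0,T]$ has $\det F=J$ and
$$v\in L^2(0,T;W^{2,4}),\qquad p\in L^2(0,T;W^{1,4}),\qquad \rho v\in H^1(0,T;H^1).\tag{2.2}$$
We use the scalar product $\langle a,b\rangle=h^{-2}\int_{\Omega^h}a\cdot b\,J\,dx$ and its norm $\|\cdot\|$. For $\phi\in H^1$ vanishing on $\Gamma^h$, (2.1) gives
$$\langle\rho\dot v-f,\phi\rangle+h^{-2}\langle\Sigma,D\phi\rangle=0.\tag{2.3}$$

The coefficients of the limit model come from Saint-Venant's solutions. Let $\varphi$ be harmonic in $S$, with $(\partial_2\varphi-\xi_3,\partial_3\varphi+\xi_2)$ tangent to $\partial S$. For $k\in\mathbb R^3$ put $\ell=k_2\xi_3-k_3\xi_2$ and
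$$\beta_k=k_1\varphi e_1-\tfrac12\ell\xi+\tfrac14|\xi|^2\nabla\ell,\qquad E_k=\operatorname{sym}(k\times\xi\,|\,\partial_2\beta_k\,|\,\partial_3\beta_k),\qquad \Sigma_k=2E_k+\ell I.$$
Then $\operatorname{tr}E_k=0$. Up to symmetry, the only nonzero entries of $\Sigma_k$ are in the column
$$\Sigma_ke_1=\big(3\ell,\ k_1(\partial_2\varphi-\xi_3),\ k_1(\partial_3\varphi+\xi_2)\big).$$
Hence, for all $\zeta\in H^1(S;\mathbb R^3)$,
$$\int_S\Sigma_ke_1=0,\qquad \int_S\xi\times\Sigma_ke_1=Hk,\qquad \int_S(\Sigma_ke_2\cdot\partial_2\zeta+\Sigma_ke_3\cdot\partial_3\zeta)=0,\tag{2.4}$$
where
$$H=\operatorname{diag}\Big(\int_S\big((\partial_2\varphi-\xi_3)^2+(\partial_3\varphi+\xi_2)^2\big),\ 3\int_S\xi_3^2,\ 3\int_S\xi_2^2\Big)>0.$$

The rod has middle curve $\gamma$, frame $R\in\mathrm{SO}(3)$, velocity $u=\dot\gamma$, angular velocity $\omega$, contact force $n$ and contact couple $m$. The laws 1)–4) read
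$$\begin{aligned}
&\gamma'=\tau:=Re_1,\qquad \dot R=\hat\omega R,\\
&\rho\dot u=n'+f,\qquad m'+\tau\times n=0,\qquad m=RHR^T\omega'.
\end{aligned}\tag{2.5}$$
At a held end $\gamma=c_i$ and $\omega=\omega_i$. At a free end $n=m=0$. Initially $R=R^0$ and, if $\rho=1$, $u=u^0$. Let $(\cdot,\cdot)$ be the product of $L^2(0,1)$. For $\phi,\psi\in H^1(0,1)$ vanishing at the held ends,
$$(\rho\dot u-f,\phi)+(m,\psi')+(n,\phi'-\psi\times\tau)=0.\tag{2.6}$$
We call a solution *regular* on $[0,T]$ if
$$\omega\in H^1(0,T;H^1)\cap L^\infty(0,T;W^{2,\infty}),\qquad n\in L^\infty(0,T;H^1),$$
and, when both ends are held, $\gamma(t,\cdot)$ never lies on a straight line. Then $R$ is Lipschitz in $(t,s)$.

To use the last condition, put $\gamma_c=\int_0^1\gamma$ and, for $\lambda\in\mathbb R^3$,
$$\vartheta_\lambda(s)=\int_0^s(\gamma-\gamma_c)\times\lambda,\qquad \mathbb I\lambda=\int_0^1\vartheta_\lambda'\times\gamma=-\int_0^1\vartheta_\lambda\times\tau.\tag{2.7}$$
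The field $\vartheta_\lambda$ vanishes at both ends, and $\mathbb I\lambda\cdot\lambda=\int_0^1|(\gamma-\gamma_c)\times\lambda|^2$. So the inertia tensor $\mathbb I$ is positive definite exactly when $\gamma$ does not lie on a line.

If $\rho=1$, the initial velocities must be compatible. For the rod we assume that $u^0$, together with some smooth $\omega^0$ and $n^0$, satisfies at $t=0$ the relation $u'=\omega\times\tau$, the last two equations of (2.5), and the end conditions on $u,\omega,n,m$. For the liquid we assume that $v^0\in W^{2,4}$, together with some $p^0\in W^{1,4}$, satisfies the divergence and boundary conditions of (2.1) at $t=0$, and that
$$h^{-1/2}\|v^0-u^0\|+h\|e(v^0)\|+h^2\|\operatorname{div}(J\Sigma^0F^{-T})\|\le C,\tag{2.8}$$
where $\Sigma^0$ is the stress of $(v^0,p^0)$. All this holds trivially if the thread and the grips start from rest. See Remark 5.4 for general $u^0$.

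We need three classical results; see [7] for (a), [12, Section III.3] for (b), and [1] for (c).

**Theorem 2.1.** *Let $A\subset\mathbb R^3$ be a bounded Lipschitz domain.*

*(a) Korn's inequality $\|\nabla z\|_{L^2}\le C(\|\operatorname{sym}\nabla z\|_{L^2}+\mathcal N(z))$ holds if $\mathcal N(z)$ is $\|z\|_{L^2}$, or $|\int_A\operatorname{skw}\nabla z|$, or the $L^2$ norm of $z$ on a nonempty open part of $\partial A$.*

*(b) On functions of mean zero, the divergence has a linear right inverse that is bounded from $L^2$ to $H^1_0$. Its kernel is $O(|x-\tilde x|^{-2})$, so it is also bounded from $L^1$ to $L^{4/3}$.*

*(c) Let $\Gamma_D,\Gamma_N$ be smooth open parts of $\partial A$ with disjoint closures. Let $A'\subset A$ be open and at positive distance from the rest of $\partial A$. For $q\in\{2,4\}$ and $\Sigma=2\operatorname{sym}\nabla z-pI$,*
$$\begin{aligned}
\|z\|_{W^{2,q}(A')}+\|p\|_{W^{1,q}(A')}\le C\big(&\|\operatorname{div}\Sigma\|_{L^q}+\|\operatorname{div}z\|_{W^{1,q}}+\|\Sigma\nu\|_{W^{1-1/q,q}(\Gamma_N)}\\
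&+\|z\|_{W^{2-1/q,q}(\Gamma_D)}+\|z\|_{H^1}+\|p\|_{L^2}\big).
\end{aligned}$$
*Weak solutions with such data have this regularity, also in smooth curvilinear coordinates and with smooth lower order terms.*

Throughout, $h$ is small and constants are independent of $h$ unless we say otherwise.

## 3. The Stokes system in a deformed thread

We first magnify the thread. Let $U=h^{-1}\Omega^h$, and keep the notation $y,F,D,J,\Gamma_i$ on $U$, with $\Gamma$ the union of the grip surfaces. The norms of $L^q(U)$ and $W^{1,q}(U)$, with weight $J$, are $|\cdot|_q$ and $|\cdot|_{1,q}$. Note that $\|J-1\|_{W^{1,\infty}(U)}\le Ch$.

Choose nodes $0=l_0<\dots<l_{j_*}=1/h$ with gaps in $[1,2]$, the first and last gaps being $2$. The *cells* are $U_j=(l_j-2,l_j+2)\times S$ for $0<j<j_*$, the set $U_0=P_0\cup((0,2)\times S)$, and the analogous set $U_{j_*}$. They have bounded overlap, and only three shapes occur up to translation. Replacing the half-length $2$ by $3/2$ gives smaller cells $U_j'$ that still cover $U$. In particular, Sobolev inequalities hold on $U$ with uniform constants.

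For a small fixed $\theta_0$ let
$$\mathcal O=\{y\in W^{2,4}(U;\mathbb R^3):\ \theta(y):=|\operatorname{dist}(F,\mathrm{SO}(3))|_\infty+|\nabla F|_4<\theta_0\}.$$
If $y\in\mathcal O$, then on each cell $F$ is within $C\theta_0$ of a constant rotation, in $W^{1,4}$ and uniformly. Our estimates are invariant under rotations of the target, so on a single cell we may take this rotation to be $I$. A *rigid field* is a field $\Phi+\psi\times y$ with constant $\Phi,\psi$. It satisfies $e=0$ exactly.

**Lemma 3.1.** *Let $y\in\mathcal O$.*

*(a) For $z\in H^1(U)$ there are rigid fields $r_j$ with*
$$\|z-r_j\|_{H^1(U_j)}\le C\|e(z)\|_{L^2(U_j)}.$$
*If $z$ equals a rigid field on $\Gamma_i$, that field can be taken in the corresponding end cell. Moreover, $|z|_{1,2}\le C(|z|_2+|e(z)|_2)$.*

*(b) There is a linear operator $\mathcal B_y$ such that $\mathcal B_y\sigma=0$ on $\Gamma$ and*
$$\operatorname{tr}D\mathcal B_y\sigma=\sigma,\qquad |\mathcal B_y\sigma|_{1,2}\le C|\sigma|_2,\qquad |\mathcal B_y\sigma|_{4/3}\le C|\sigma|_1.$$
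*Along a motion with $\det F=J$ one has $\partial_t\mathcal B_y\sigma=L\mathcal B_y\sigma+\mathcal B_y\dot\sigma$.*

*Proof.* (a) Choose $r_j$ so that $z-r_j$ and $\operatorname{skw}D(z-r_j)$ have mean zero on $U_j$, or so that $z-r_j$ vanishes on $\Gamma_i$. Since $|D\phi-\nabla\phi|\le C\theta_0|\nabla\phi|$, the claims follow from Theorem 2.1(a) by absorption and summation.

(b) Split $\sigma$ by a fixed partition of $U$ into pieces supported in the cells. Enlarge each cell by a small ball centered on its lateral free surface. Correct the mean of the piece by a bump in the part of the ball outside $U$, apply Theorem 2.1(b), and extend by zero. Summing gives a right inverse $\mathcal B$ of the divergence on $U$ with the stated bounds. Put
$$\mathcal B_y\sigma=(\det F)^{-1}F\,\mathcal B(\sigma\det F).$$
Piola's identity gives $\operatorname{tr}D\mathcal B_y\sigma=\sigma$. The bounds persist because $W^{1,4}$ functions are multipliers on $H^1(U_j)$. The last formula follows from $\dot F=LF$. ∎

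**Lemma 3.2.** *Let $y\in\mathcal O$, $\Lambda\ge0$, $a\in L^4$ and $g\in W^{2,4}$. The problem*
$$\begin{aligned}
&\Lambda Jv-\operatorname{div}(J\Sigma F^{-T})=Ja,\qquad \operatorname{tr}Dv=0\quad\text{in }U,\\
&\Sigma F^{-T}\nu=0\ \text{ on }\partial U\setminus\Gamma,\qquad v=g\ \text{ on }\Gamma
\end{aligned}$$
*has a unique solution $(v,p)\in W^{2,4}\times W^{1,4}$, which depends smoothly on $(y,a,g)$. If $\Lambda=0$ and $g$ equals a rigid field on each $\Gamma_i$, then*
$$|\nabla L|_q+|\Sigma|_{1,q}\le C\big(|e(v)|_2+|a|_2+|a|_q\big),\qquad q=2,4.\tag{3.1}$$

*Proof.* We begin with (3.1). Testing with $\mathcal B_yp$ gives
$$|\Sigma|_2\le C(|e(v)|_2+|a|_2).$$
Let $r_j=\Phi_j+\psi_j\times y$ be given by Lemma 3.1(a) for $v$. The pair $(v-r_j,p)$ has the same stress as $(v,p)$, and $v-r_j$ vanishes on the grip if the cell has one. On $U_j$ the coefficients differ from those of the Stokes system by $C(\theta_0+h)$ in $W^{1,4}$, and $W^{1,4}$ functions are multipliers on $W^{1,q}$. So Theorem 2.1(c) gives
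$$\begin{aligned}
\|v-r_j\|_{W^{2,q}(U_j')}+\|p\|_{W^{1,q}(U_j')}\le{}&C\big(\|a\|_{L^q(U_j)}+\|\Sigma\|_{L^2(U_j)}\big)\\
&+C(\theta_0+h)\big(\|\nabla(v-r_j)\|_{W^{1,q}(U_j)}+\|p\|_{W^{1,q}(U_j)}\big).
\end{aligned}$$
Now $\nabla(v-r_j)=(L-\hat\psi_j)F$. Hence the left side controls $\|\nabla L\|_{L^q}+\|\Sigma\|_{W^{1,q}}$ on $U_j'$. By Poincaré's inequality and Lemma 3.1(a), the last bracket is bounded by a multiple of the same quantity on $U_j$. We sum the $q$-th powers, use $\ell^2\subset\ell^q$, and absorb the last term. This proves (3.1).

For solvability fix $h$. Consider the operator that sends $(v,p)$ to the left sides of the four equations, with values in $L^4\times W^{1,4}\times W^{3/4,4}\times W^{7/4,4}$. It depends smoothly on $y$. The same localization bounds $(v,p)$ by its image and by compact terms, so the range is closed. An element of the kernel has $e(v)=0$ by the energy identity. Then $v=0$ by Lemma 3.1(a), passing from cell to cell, and $p=0$ by Lemma 3.1(b).

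For smooth $y$ the operator is onto. Indeed, Lemma 3.1 gives the coercivity and the inf-sup condition needed for a weak solution, and Theorem 2.1(c) gives its regularity. Smooth maps are dense in $\mathcal O$, and the index of a semi-Fredholm operator is locally constant. Thus the operator is an isomorphism for every $y\in\mathcal O$. ∎

We return to $\Omega^h$. We write $y\in\mathcal O$ and $\theta(y)$ with reference to the magnified map $h^{-1}y(h\,\cdot)$, and we put $\bar y(s)=\int_Sy(se_1+h\xi)\,d\xi$. In these variables
$$\|\mathcal B_y\sigma\|+h\|\nabla\mathcal B_y\sigma\|\le Ch\|\sigma\|.\tag{3.2}$$

**Corollary 3.3.** *Let $y\in\mathcal O$, let $z\in H^1(\Omega^h)$ vanish on $\Gamma^h$, and put $Z=h^{-1}\|e(z)\|$. There are Lipschitz functions $\phi,\psi$ of $s$, vanishing at the held ends, such that $z=\phi+\psi\times(y-\bar y)+\zeta$ and*
$$\|\phi\|_{H^1(0,1)}+\|\psi\|_{H^1(0,1)}+h^{-1}\|\phi'-\psi\times\bar y'\|_{L^2(0,1)}+h^{-1}\|\nabla\zeta\|+h^{-2}\|\zeta\|\le CZ.$$
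*In particular, $\|z\|\le CZ$ and $\|z-\phi\|+\|Dz-\hat\psi\|\le ChZ$.*

*Proof.* Take $r_j=\Phi_j+\psi_j\times y$ from Lemma 3.1(a), with $r_j=0$ at the held ends. Let $\Phi,\psi$ be the piecewise affine interpolants of $\Phi_j,\psi_j$ at the nodes $hl_j$. Put
$$\phi=\Phi+\psi\times\bar y,\qquad \zeta=z-\Phi-\psi\times y.$$
Between two nodes, $\zeta$ is a convex combination of $z-r_j$ and $z-r_{j+1}$. There $\Phi'+\psi'\times y$ equals $r_{j+1}-r_j$ divided by the gap, and its cross-sectional mean is $\phi'-\psi\times\bar y'$. Likewise, $\hat\psi'$ equals $D(r_{j+1}-r_j)$ divided by the gap. Rescaling Lemma 3.1(a) and summing over $j$ bounds $\psi'$, $\phi'-\psi\times\bar y'$ and $\zeta$ as claimed. The remaining bounds follow from $\phi(0)=\psi(0)=0$ and $|y-\bar y|\le Ch$. ∎

## 4. A priori estimates

To have solutions that are smooth in time, we replace the time derivative in the inertial term by its Yosida approximation. For $\rho=1$ and small $\eta>0$ we replace $\dot v$ in (2.1) and (2.3) by $\alpha$, where
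$$\dot b=\alpha=\frac{v-b}{\eta},\qquad b(0)=v^0-\eta\alpha^0,\qquad \alpha^0=f(0)+h^{-2}J^{-1}\operatorname{div}(J\Sigma^0F^{-T}).$$
For $\rho=0$ nothing is changed, and $b$ and $\alpha$ are omitted. We call this the *relaxed problem*. We always take $\eta\le h^5$, and as small as needed in terms of $h$.

By Lemma 3.2, $(v,p)$ is a smooth function of $(t,y,b)$. So the relaxed problem is an ordinary differential equation for $(y,b)$ in $\mathcal O\times L^4$. Since $\theta(y^0)\le Ch^{3/4}$, it has a smooth local solution. For this solution $\det F=J$, and on $\Gamma_i^h$ the velocity is the rigid field $\dot c_i+\omega_i\times(y-c_i)$. If $\rho=1$, then $v(0)=v^0$ and $\alpha(0)=\alpha^0$.

Let $\Xi(t)$ be the largest oscillation of $L(t)$ over a cell $hU_j$.

**Proposition 4.1.** *Fix $K$ and $T$. Suppose that the relaxed solution exists on $[0,t_1)$, with $t_1\le T$, and satisfies there*
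$$\rho\|b(t)\|^2+h^{-2}\int_0^t\|e(v)\|^2\le K.\tag{4.1}$$
*Then, for $h$ small in terms of $K$, $T$ and the data,*
$$\sup_{t<t_1}\theta(y(t))\le Ch^{1/2},\qquad \int_0^{t_1}\Xi^2\,dt\le Ch.\tag{4.2}$$
*Moreover, the norms in (2.2) and the norm of $\rho\alpha$ in $L^\infty(L^2)\cap L^2(L^4)$ are bounded by a constant that may depend on $h$, but not on $\eta$ or $t_1$.*

*Proof.* We divide lengths by $h$ and times by $h^4$, and keep the same letters. Velocities are multiplied by $h^3$, the fields $L$ and $\Sigma$ by $h^4$, and $\alpha$ and $f$ by $h^7$. With $[\cdot,\cdot]$ the product of $L^2(U,J\,dx)$, the equation becomes
$$[\rho\alpha-f,\phi]+[\Sigma,D\phi]=0.\tag{4.3}$$
Write $e=e(v)$ and $\epsilon^2=K'h^5$. If the constant $K'$ is large, (4.1) and (2.8) give
$$\rho|b|_2^2+\int_0^{t_1}|e|_2^2\le\epsilon^2,\qquad \rho\big(|\alpha(0)|_2^2+|e(0)|_2^2\big)\le\epsilon^2.$$
We also have $\eta\le1$, $\epsilon^2t_1\le Ch$, and
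$$|f|_2+|f|_4+|\dot f|_2+|\dot g|_{1,2}+|\ddot g|_{1,2}\le Ch^{13/2}\le\epsilon^2.$$

STEP 1 (the acceleration, for $\rho=1$). Put
$$\mathcal E=\tfrac{1+\eta}2|\alpha|_2^2+|e|_2^2,\qquad \mathcal D=|\alpha|_2^2+\eta|\dot\alpha|_2^2+2|\dot e|_2^2,$$
and consider an initial time interval on which $\mathcal E\le4\epsilon^2$. Since $v=b+\eta\alpha$, Lemma 3.1(a) and (3.1) with $q=2$ give
$$|L|_{1,2}\le C\epsilon,\qquad |\Sigma|_{1,2}\le C(|e|_2+|\alpha|_2+\epsilon^2)\le C\epsilon.$$
The same bounds hold in $L^4$. From $\dot v=\alpha+\eta\dot\alpha$, $\dot L=D\dot v-L^2$ and Lemma 3.1(a) we get
$$|\dot v|_{1,2}+|\dot L|_2\le C(\mathcal D^{1/2}+\epsilon^2).$$

The field $\phi=\dot v-\dot g$ vanishes on $\Gamma$. It satisfies $D\phi=\dot L+N$, where
$$\operatorname{tr}\dot L=0,\qquad N=L^2-D\dot g,\qquad |N|_2\le C\epsilon^2.$$
Differentiating (4.3) with a fixed test function gives
$$[\dot\alpha-\dot f,\phi]+[\dot\Sigma,D\phi]=[\Sigma,D\phi\,L].$$
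We insert $\phi=\dot v-\dot g$ here and in (4.3), and add the results. With $\mathcal R=[\alpha,\dot g]-[\Sigma,N]$ we obtain
$$\frac{d}{dt}(\mathcal E-\mathcal R)+\mathcal D=[\alpha,\dot g-\ddot g]+[f+\dot f,\phi]+[\Sigma,\dot N-N+D\phi\,L].$$
Here $|\mathcal R|\le C\epsilon^3$ and $\dot N=\dot LL+L\dot L-D\ddot g+D\dot g\,L$. In the triple products we put $\Sigma$ and $L$ in $L^4$. The right side is then at most
$$C\epsilon^2\big(|e|_2+\mathcal D^{1/2}+\epsilon^2\big)\le\tfrac12\mathcal D+|e|_2^2+C\epsilon^4.$$
Integration gives
$$\mathcal E(t)+\tfrac12\int_0^t\mathcal D\le2\epsilon^2+C\epsilon^3+C\epsilon^4t_1\le3\epsilon^2.$$
By continuity this holds on all of $[0,t_1)$. In particular $\int|\dot v|_{1,2}^2\le C\epsilon^2$. Since $\eta\dot\alpha+\alpha=\dot v$, Young's inequality for convolutions gives, for small $\eta$,
$$\int|\alpha|_4^2\le2\int|\dot v|_4^2+\eta|\alpha(0)|_4^2\le C\epsilon^2.$$

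STEP 2 (the geometry). For either value of $\rho$, (3.1) with $q=4$ now yields
$$\int_0^{t_1}\big(|\nabla L|_4^2+|\Sigma|_{1,4}^2\big)\le C\epsilon^2.\tag{4.4}$$
By Morrey's inequality this controls $|e|_\infty$ and the oscillation of $L$ on the cells. In the original variables it gives $h^4\int\Xi^2\le Ch^5$. Next, $\dot F=LF$ implies
$$\partial_t(F^TF)=2F^TeF,\qquad \tfrac12\partial_t|\nabla F|^2=\sum_i\partial_iF\cdot(\partial_iL\,F+e\,\partial_iF).$$
The skew part of $L$, which is not small in $L^1(0,t_1)$, appears only through its gradient. Therefore
$$\theta(y(t))\le C\theta(y^0)+C\int_0^{t_1}(|e|_\infty+|\nabla L|_4)\le Ch^{3/4}+C\epsilon t_1^{1/2}\le Ch^{1/2}.$$
The last assertion follows from Step 1, (4.4), and Corollary 3.3 applied to $v-g$. ∎

## 5. Convergence

Fix a regular solution of the rod model on $[0,T]$. For the relaxed solution define
$$\delta(t)=\|F-R\|_{L^\infty},\qquad \mu=\delta+h^{1/2},\qquad \kappa(t)=1+\|\dot\omega\|_{H^1(0,1)}.$$
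Then $\kappa\in L^2(0,T)$ and $|\dot\omega|+|\dot u|\le C\kappa$.

Let $k=R^T\omega'$, which is Lipschitz in $s$. Let $k_h$ be the convolution of $k\,1_{(2h,1-2h)}$ with a mollifier supported in $(-h,h)$. Then $k_h$ vanishes near the ends, $|k_h|+h|k_h'|\le C$, and
$$\|k_h-k\|_{L^2}+h\|k_h'\|_{L^2}\le Ch^{1/2},\qquad \|\dot k_h\|_{L^2}+h\|\dot k_h'\|_{L^2}\le C\kappa.\tag{5.1}$$
We put $E=hRE_{k_h}R^T$ and $\Sigma^*=hR\Sigma_{k_h}R^T$. All functions of $\xi$ are extended by zero to the end pieces.

Integrating $F-R$, starting from the grip $0$, we find for $d=\bar y-\gamma$ that
$$|d|+|d'|+|y-\gamma|\le C\mu,\qquad |y-\bar y-hR\xi|\le Ch\mu,\tag{5.2}$$
where the second bound holds in the cylindrical part.

**Lemma 5.1.** *There is $\mu_0>0$ with the following property. As long as $\mu\le\mu_0$, there is a field $w$, of class $H^1$ in time with values in $L^2$, such that $\operatorname{tr}Dw=0$ and $w=v$ on $\Gamma^h$. With $z=v-w$ and $Z=h^{-1}\|e(z)\|$, it satisfies*
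$$\|w-u\|+h^{-1}\|e(w)-E\|\le C\mu,\tag{5.3}$$
$$\|L-\hat\omega\|_{L^\infty}\le\Xi+C(Z+\mu),\tag{5.4}$$
$$\|\dot w-\dot u\|\le C\big(\kappa\mu+\|z\|+h^2(\Xi+Z)\big).\tag{5.5}$$

*Proof.* With $\vartheta=\vartheta_\lambda$ from (2.7), define
$$w_0=u+\omega\times(y-\gamma)+\vartheta\times y-\int_0^s(\omega'\times d+\vartheta'\times\bar y)+h^2R\beta_{k_h}(\xi).$$
If the end $1$ is free, we take $\lambda=0$. Otherwise we choose $\lambda$ so that the integral vanishes at $s=1$, that is,
$$\mathbb I\lambda+\int_0^1\vartheta_\lambda'\times d=-\int_0^1\omega'\times d.$$
Since $\mathbb I\ge c>0$ on $[0,T]$, this is uniquely solvable for small $\mu_0$. Using $\|\dot d\|_{L^2}\le C\|v-u\|$, we obtain
$$|\lambda|\le C\mu,\qquad |\dot\lambda|\le C(\kappa\mu+\|v-u\|).$$
Then $w_0=v$ on $\Gamma^h$. Direct estimation of $w_0$ and of its time derivative gives
$$|w_0-u|\le C\mu,\qquad \|\dot w_0-\dot u\|\le C(\kappa\mu+\|v-u\|).\tag{5.6}$$

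Since $u'=\omega\times\tau$, we have the exact formula
$$Dw_0=\hat\omega+\hat\vartheta+GF^{-1},\qquad G=\big((\omega'+\vartheta')\times(y-\bar y)\big)\otimes e_1+h^2\nabla(R\beta_{k_h}),$$
with $G=0$ in the end pieces. By (5.1) and (5.2), $|G|\le Ch$ and
$$\big\|G-hR\,(k_h\times\xi\,|\,\partial_2\beta_{k_h}\,|\,\partial_3\beta_{k_h})\big\|\le Ch\mu.$$
Thus $\|e(w_0)-E\|\le Ch\mu$. As $\operatorname{tr}E=0$, the function $\sigma=\operatorname{tr}(GF^{-1})$ satisfies $\|\sigma\|\le Ch\mu$. We set
$$w=w_0-w_1,\qquad w_1=\mathcal B_y\sigma.$$
By (3.2), $\|w_1\|+h\|\nabla w_1\|\le Ch^2\mu$, and (5.3) follows.

For (5.4), take $\psi$ from Corollary 3.3 and write
$$L-\hat\omega=(\hat\psi+\hat\vartheta+GF^{-1})+(Dz-\hat\psi-Dw_1).$$
The first bracket is bounded pointwise by $C(Z+\mu)$. The second has norm at most $Ch(Z+\mu)$, so its mean over any cell is at most $Ch^{1/2}(Z+\mu)$. The oscillation of $L-\hat\omega$ on a cell is at most $\Xi+Ch$. This gives (5.4).

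Finally, $|\partial_t(y-\bar y)|\le Ch\|L\|_{L^\infty}$ and (5.1) give
$$\|\dot\sigma\|\le Ch(\kappa+|\dot\lambda|+\|L\|_{L^\infty}).$$
By Lemma 3.1(b) and (3.2), $\|\dot w_1\|\le Ch^2(\kappa+|\dot\lambda|+\|L\|_{L^\infty})$. Together with (5.4), (5.6) and $\|v-u\|\le\|z\|+C\mu$, this proves (5.5). ∎

**Lemma 5.2.** *Let $\mu\le\mu_0$, let $z\in H^1(\Omega^h)$ vanish on $\Gamma^h$, and put $Z=h^{-1}\|e(z)\|$. Then*
$$\big|\langle\rho\dot u-f,z\rangle+h^{-2}\langle\Sigma^*,Dz\rangle\big|\le C\kappa\mu Z.$$

*Proof.* Decompose $z$ as in Corollary 3.3 and put $a=\phi'-\psi\times\bar y'$. In the cylindrical part
$$Dz=\hat\psi+\big((a+\psi'\times(y-\bar y))\otimes e_1+\nabla\zeta\big)F^{-1}.$$
The symmetric matrix $\Sigma^*$ is orthogonal to $\hat\psi$. Also $|\Sigma^*|\le Ch$, and the large bracket has norm at most $ChZ$. So, with an error $C\mu Z$, we may replace $F^{-1}$ by $R^T$, $y-\bar y$ by $hR\xi$, and $J$ by $1$. Up to this error, $h^{-2}\langle\Sigma^*,Dz\rangle$ equals
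$$h^{-1}\int_0^1\!\!\int_S\Big(R\Sigma_{k_h}e_1\cdot(a+h\psi'\times R\xi)+R\Sigma_{k_h}\cdot\nabla\zeta\Big)\,d\xi\,ds.$$
By (2.4), the term with $a$ and the terms with $\partial_2\zeta,\partial_3\zeta$ vanish. The term with $\psi'$ is
$$(RHk_h,\psi')=(m,\psi')+O(h^{1/2}Z).$$
In the term with $\partial_1\zeta$ we integrate by parts in $s$. By (5.1) it is at most $Ch^{-3/2}\|\zeta\|\le Ch^{1/2}Z$. Hence
$$h^{-2}\langle\Sigma^*,Dz\rangle=(m,\psi')+O(\mu Z).$$
Since $\|z-\phi\|\le ChZ$ and the end pieces have relative volume $O(h)$,
$$\langle\rho\dot u-f,z\rangle=(\rho\dot u-f,\phi)+O(\kappa hZ).$$
By (2.6), the two main terms add up to $-(n,a+\psi\times d')=O(\mu Z)$. ∎

**Theorem 5.3.** *Let $(\gamma,R)$ be a regular solution of the rod model on $[0,T]$. If $\rho=1$, let the initial velocities be as in Section 2. There are $h_0>0$ and $C$ such that, for $h<h_0$, problem (2.1) has a unique strong solution on $[0,T]$, and*
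$$\sup_{0\le t\le T}\Big(\|y-\gamma\|_{L^\infty}+\|\nabla y-R\|_{L^\infty}+\rho\|v-\dot\gamma\|\Big)\le Ch^{1/2},\tag{5.7}$$
$$\int_0^T\Big(\|v-\dot\gamma\|^2+\big\|h^{-1}e(v)-RE_kR^T\big\|^2\Big)\,dt\le Ch,\qquad k=R^T\omega'.\tag{5.8}$$

*Proof.* STEP 1 (the relative energy). Consider the relaxed solution while $\mu\le\mu_0$, and let $w,z,Z$ be as in Lemma 5.1. Since $\operatorname{tr}Dz=0$,
$$\langle\Sigma-\Sigma^*,Dz\rangle=2\langle e(z)+e(w)-E,e(z)\rangle\ge h^2(2Z^2-C\mu Z).$$
We test the relaxed equation with $z$ and subtract Lemma 5.2. This gives
$$\rho\langle\alpha-\dot w,z\rangle+2Z^2\le C\kappa\mu Z+\rho\|\dot w-\dot u\|\,\|z\|.$$
For $\rho=1$ we have $z=b-w+\eta\alpha$. Hence
$$\langle\alpha-\dot w,z\rangle\ge\frac12\frac{d}{dt}\|b-w\|^2+\frac\eta2\|\alpha\|^2-\frac\eta2\|\dot w\|^2,\qquad \|z\|^2\le2\|b-w\|^2+2\eta^2\|\alpha\|^2.$$
We use (5.5), $\|z\|\le CZ$, $\|\dot w\|\le C(\kappa+Z+\Xi)$ and $\eta\le h^5$. After absorption,
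$$\frac\rho2\frac{d}{dt}\|b-w\|^2+\frac32Z^2\le C\big(\kappa^2\mu^2+\rho\|b-w\|^2+\Xi^2\big).$$
On the other hand,
$$\partial_t(F-R)=\hat\omega(F-R)+(L-\hat\omega)F,$$
so (5.4) gives $\dot\delta\le C(\Xi+Z+\mu)$. Therefore $\mathcal G=\rho\|b-w\|^2+\delta^2+h$ satisfies
$$\tfrac12\dot{\mathcal G}+Z^2\le C\kappa^2\mathcal G+C\Xi^2.$$
By (2.8), (5.3) and $\delta(0)\le Ch$, we have $\mathcal G(0)\le Ch$. Since $\kappa\in L^2(0,T)$, Gronwall's lemma yields
$$\mathcal G(t)+\int_0^tZ^2\le C\Big(h+\int_0^t\Xi^2\Big).\tag{5.9}$$

STEP 2 (continuation). Let $[0,t_1)$ be the largest subinterval of $[0,T)$ on which the relaxed solution exists and the left side of (5.9) is at most $\mu_0^2/4$. On this interval $\mu\le\mu_0$. By (5.3), condition (4.1) holds with a constant $K$ independent of $h$ and $\eta$. Proposition 4.1 and (5.9) then give
$$\mathcal G(t)+\int_0^tZ^2\le Ch,\qquad \theta(y(t))\le Ch^{1/2}.\tag{5.10}$$
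The same proposition bounds $(\dot y,\dot b)$ in $L^2(W^{2,4}\times L^4)$. So $(y,b)$ has a limit in $\mathcal O\times L^4$ as $t\to t_1$. For small $h$ we conclude that $t_1=T$.

STEP 3 (removal of the relaxation). Let $\rho=1$, fix $h$, and let $\eta\to0$. By Proposition 4.1, along a subsequence $y$ converges in $C([0,T];C^1(\overline{\Omega^h}))$, and $v,p,\alpha$ converge weakly in the spaces listed there. Since $v-b=\eta\alpha\to0$ in $L^\infty(L^2)$, the limit of $\alpha$ is $\dot v$. The weak equation and the constraint are linear in $(\alpha,v,p)$, with uniformly convergent coefficients. So the limit is a strong solution.

For either value of $\rho$, the estimates (5.7) and (5.8) follow from (5.10), (5.1)–(5.3), $\|z\|\le CZ$ and lower semicontinuity.

STEP 4 (uniqueness). Here constants may depend on $h$ and on the solutions. Let $(y_1,v_1,p_1)$ be the solution just found, and let $(y_2,v_2,p_2)$ be another one. Let $D$ and $e$ refer to $y_1$. Put
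$$z=v_1-v_2,\qquad G=F_1-F_2,\qquad \sigma=\operatorname{tr}Dz=\operatorname{tr}\big(\nabla v_2(F_2^{-1}-F_1^{-1})\big),$$
and let $\beta=\mathcal B_{y_1}\sigma$ and $\phi=z-\beta$. By (2.2) there is $\chi\in L^2(0,T)$, $\chi\ge1$, such that
$$\|\beta\|_{H^1}\le\chi\|G\|,\qquad \rho\|\dot\sigma\|_{L^1}\le\chi\|G\|+C\|\nabla z\|.$$
Lemma 3.1(b) gives $\rho\|\dot\beta\|_{L^{4/3}}\le C(\chi\|G\|+\|\nabla\phi\|)$.

We test the difference of the two equations (2.3) with $\phi$. The pressure difference drops out, because $\operatorname{tr}D\phi=0$. After enlarging $\chi$, Korn's inequality gives
$$\frac\rho2\frac{d}{dt}\|\phi\|^2+c\|\nabla\phi\|^2\le C\chi\|G\|\,\|\nabla\phi\|+\rho\|\dot\beta\|_{L^{4/3}}\|\phi\|_{L^4}.$$
Now use $\|\phi\|_{L^4}\le C\|\phi\|^{1/4}\|\nabla\phi\|^{3/4}$ and $\dot G=\nabla\phi+\nabla\beta$. We obtain
$$\frac{d}{dt}\big(\rho\|\phi\|^2+\|G\|^2\big)\le C\chi^2\big(\rho\|\phi\|^2+\|G\|^2\big).$$
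Hence $G=0$, and the two solutions coincide. ∎

**Remark 5.4.** Data satisfying (2.8) exist for every compatible $u^0$. By Lemma 3.2 we can solve
$$h^{-2}J(v^0-w(0))=\operatorname{div}(J\Sigma^0F^{-T})$$
with the divergence and boundary conditions of (2.1). Here $w(0)$ is the field of Lemma 5.1, built from $y^0$, $u^0$ and $\omega^0$. Testing with $v^0-w(0)$ gives
$$h^{-2}\|v^0-w(0)\|^2+\|e(v^0)\|^2\le\|e(w(0))\|^2\le Ch^2,$$
which implies (2.8).

**Remark 5.5.** If $\gamma(t,\cdot)$ is injective for all $t\le T$, then so is $y(t,\cdot)$ for small $h$. Indeed, points $x,\tilde x\in\Omega^h$ are joined in $\Omega^h$ by a path of length at most $C|x-\tilde x|$. So (5.7) gives $|y(x)-y(\tilde x)|\ge\frac12|x-\tilde x|$ below a fixed distance. The remaining pairs are separated because $y$ is uniformly close to $\gamma$. In this case we have solved the usual Eulerian free boundary problem. Otherwise the solution describes an immersed liquid body.

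## 6. Solvability of the limit model

It remains to show that the regular solution required by Theorem 5.3 exists. Let $\iota(t)$ be the least eigenvalue of $\mathbb I(t)$.

**Proposition 6.1.** *If both ends are held, assume that $\gamma^0$ is not straight on $[0,1]$. There are $T^*\in(0,\infty]$ and a unique solution of the rod model that is regular on $[0,T]$ for every $T<T^*$. If the end $1$ is free, or if both grips are at rest, then $T^*=\infty$. In general, $T^*<\infty$ implies $\liminf_{t\to T^*}\iota(t)=0$.*

*Proof.* We relax the inertia as before, replacing $\dot u$ by $\alpha=\dot b=(u-b)/\eta$. The initial value is $b(0)=u^0-\eta((n^0)'+f(0))$. Let $R\in C([0,1];\mathrm{SO}(3))$ and $b\in L^2$ be given, and put $\gamma=c_0+\int_0^s\tau$. We minimize
$$\frac{\rho}{2\eta}\|u-b\|_{L^2}^2+\frac12(RHR^T\omega',\omega')-(f,u)$$
over $\omega\in H^1$, where $u=\dot c_0+\int_0^s\omega\times\tau$, subject to $u=\dot c_i$ and $\omega=\omega_i$ at the held ends.

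By (2.7), the constraint $u(1)=\dot c_1$ is nondegenerate when $\iota>0$. So the minimizer is unique and depends smoothly on $(t,R,b)$. It satisfies (2.6) with $\alpha$ in place of $\dot u$, and $n(1)$ is the Lagrange multiplier. Thus $\dot R=\hat\omega R$, $\dot b=\alpha$ is an ordinary differential equation. For $\rho=1$, the initial values of $\omega$ and $\alpha$ do not depend on $\eta$.

We estimate the solution for $t\le T$ while $\iota\ge\iota_0$; for a free end this restriction is omitted. Norms without a subscript are now those of $L^2(0,1)$, and $X=1+\|\omega\|_{H^1}$. If the end $1$ is held, we bound $n(1)$ by testing (2.6) with $(0,\vartheta_\lambda)$. In either case
$$\|n\|_{H^1}\le C(\rho\|\alpha\|+X).\tag{6.1}$$

STEP 1 (energy). For a free end let $\omega^*=\omega_0$. Otherwise let $\omega^*=(1-s)\omega_0+s\omega_1+\vartheta_\lambda$, with $\lambda$ chosen so that $u^*=\dot c_0+\int_0^s\omega^*\times\tau$ satisfies $u^*(1)=\dot c_1$. Then $\|\omega^*\|_{H^1}\le C$. An integration by parts expresses $u^*$ through $\gamma$ instead of $\tau$, so $\|\dot u^*\|\le C(1+\|u\|)$. Testing with $(u-u^*,\omega-\omega^*)$, and treating the relaxation as in Theorem 5.3, we get for small $\eta$
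$$\rho\frac{d}{dt}\|b-u^*\|^2+cX^2\le C(1+\rho\|b-u^*\|^2).$$
Hence $\int X^2\,dt\le C$.

STEP 2 (time derivatives). Let $g,\varpi$ be smooth functions of $(t,s)$ equal to $\dot c_i,\omega_i$ at the held ends. Put $\phi=\dot u-\dot g$, $\psi=\dot\omega-\dot\varpi$, and
$$N=\phi'-\psi\times\tau=\omega\times(\omega\times\tau)-\dot g'+\dot\varpi\times\tau.$$
Then $|N|\le CX^2$ and $|\partial_t(RHR^T)|\le CX$. Testing (2.6) with $(\phi,\psi)$ and using (6.1), we find
$$\frac{d}{dt}\Big(\frac{\rho\eta}2\|\alpha\|^2+\frac12(m,\omega')-(f,u)\Big)+\frac\rho2\|\alpha\|^2\le CX^4.$$
Up to an additive constant, the bracket is comparable to $\rho\eta\|\alpha\|^2+X^2$. Step 1 and Gronwall's lemma give $X\le C$.

The time derivative of (2.6), tested with the same pair, is
$$(\rho\dot\alpha-\dot f,\phi)+(\dot m,\psi')+(\dot n,N)=(n,\psi\times\dot\tau).$$
Since $|\dot N|+|\dot u|\le C(1+\|\dot\omega\|_{H^1})$, it yields
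$$\frac{d}{dt}\Big(\frac\rho2\|\alpha\|^2-\rho(\alpha,\dot g)+(n,N)\Big)+c\|\dot\omega'\|^2\le C(1+\rho\|\alpha\|)(1+\|\dot\omega\|_{H^1}).$$
By (6.1), the bracket is $\frac\rho2\|\alpha\|^2+O(1+\rho\|\alpha\|)$. Hence $\rho\|\alpha\|\le C$ and $\int\|\dot\omega\|_{H^1}^2\,dt\le C$.

It follows that $n$, $m'$, $m$ and $\omega'$ are bounded. Since $\dot R'=\hat\omega R'+\hat\omega'R$, so is $R'$, and therefore so is $\omega''$.

STEP 3 (passage to the limit). These bounds are independent of $\eta$. They make $\iota$ Lipschitz in time, and they continue the solution while $\iota\ge\iota_0$. As $\eta\to0$, a subsequence of the frames $R$ converges uniformly, and $\omega,n,\rho\alpha$ converge weakly. The limit is a regular solution. Taking $T=j$ and $\iota_0=1/j$, and passing to a diagonal subsequence, we obtain $T^*$ with the stated alternative. For a free end this gives $T^*=\infty$.

Suppose that both grips are at rest and $T^*<\infty$. The identity
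$$\frac\rho2\frac{d}{dt}\|u\|^2+(m,\omega')=(f,u)$$
bounds $\omega'$ in $L^2(0,T^*;L^2)$, and hence $R$ in $H^1(0,1)$. Along a sequence of times with $\iota\to0$, the curves then converge to a $C^1$ curve of unit speed lying on a line. This curve is a segment of length $1$, which contradicts $|c_1-c_0|<1$.

Finally, by Theorem 5.3 and Remark 5.4, two regular solutions with the same data are limits of the same three-dimensional flows. So they coincide. ∎

Theorem 5.3 and Proposition 6.1 together justify the laws 1)–4) on every interval $[0,T]$ with $T<T^*$, under assumptions on the data alone. In particular, they do so on every finite time interval for a thread with a free end and for a slack thread between fixed grips. The excluded case of a straight thread between two grips is a different regime: there the liquid must stretch to let the grips move apart.

**Remark 6.2.** For a circular cross-section, $H=\operatorname{diag}(2,3,3)\int_S\xi_2^2$, which gives the usual twisting and bending coefficients [2, 17]. Let $\rho=0$ and $f=0$, and let $R$ be the rotation by an angle $\Theta(t,s)$ about $e_3$. Then $n$ depends only on time, and (2.5) reduces to
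$$H_{33}\,\dot\Theta''=n_1\sin\Theta-n_2\cos\Theta.$$
Up to the value of the constant, this is the viscida equation of [6].
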